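\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}
\begin{center}
{\bfseries\Large Fr\"oberg's conjecture for general forms in four variables}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize {\sc Abstract.}
We compute the Hilbert series of an ideal generated by general forms in
four variables over a field of characteristic zero, with no restriction on
the number of forms or on their degrees. The answer is the one conjectured
by Fr\"oberg in 1985, which was known in this generality only in at most
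three variables. The proof specializes all but two of the forms to
multiples of one linear form, and controls the resulting syzygies by means
of the uniform position of a plane section of a space curve. As a
consequence, every algebra defined by general forms in five variables has
the weak Lefschetz property.

\medskip\noindent
\emph{Mathematics Subject Classification:} 13D40, 13E10, 14H50, 14N05.
\end{quote}

\section{Introduction}

The Hilbert function of an ideal generated by forms of given degrees is
smallest when the forms are general, and it is a basic problem to find this
minimum. For general forms $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r$ in
$n$ variables, Fr\"oberg \cite{Fr} conjectured that the quotient ring has
Hilbert series
\begin{equation}\label{fro}
\left[\frac{\prod_{i=1}^r(1-z^{d_i})}{(1-z)^n}\right].
\end{equation}
The brackets mean that the first coefficient which is not positive, and all
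the later ones, are replaced by zero. The formula is classical for
$r\le n$. It was proved for $n=2$ by Fr\"oberg \cite{Fr} and for $n=3$ by
Anick \cite{An}, and for $r=n+1$ it follows in characteristic zero from a
theorem of Stanley \cite{St}.

The purpose of this paper is to settle the case $n=4$. Fr\"oberg showed
that (\ref{fro}) is always a lower bound in the lexicographic order, so
what is needed is an upper bound. The essential point is to show that the
ideal contains all the forms of degree $t$ whenever this is predicted.

The proof is an induction on $t$ and runs as follows. The two forms of
lowest degree define a smooth curve $C\subset\PP^3$. We look for the
remaining forms in the shape
$$f_j=xg_j+\varepsilon u_j,$$
where $x$ is a linear form. By induction, for $\varepsilon=0$ the ideal
contains all the multiples of $x$ of degree $t$. What is missing lives on
the plane section $\Gamma=C\cap\{x=0\}$. To first order in $\varepsilon$,
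each syzygy $(w_j)$ of the forms $g_j$ on $C$ contributes the element
$\sum u_jw_j|_\Gamma$, and we must show that these elements fill the
missing part.

The syzygies are not known explicitly. However, they do not depend on $x$.
Hence the monodromy of the plane sections of $C$ forces them to behave in
the same way on any two subsets of $\Gamma$ of equal size, and Rado's
theorem on independent transversals turns this symmetry into a statement of
maximal rank (Proposition \ref{uniform}). This would be enough if the
values of the $u_j$ on $\Gamma$ could be prescribed freely. In general they
can be prescribed only on a part of $\Gamma$. To deal with the other part
we need lower bounds for certain projections of the space of syzygies. We
obtain them by proving a stronger statement, in which some of the forms are
required to have a common linear factor (Theorem \ref{bound}).

In this way we arrive at the following result (Theorem \ref{main}).

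\begin{mainthm}
Let $d_1,\dots,d_r$ be any positive integers, and let $f_1,\dots,f_r$ be
general forms of these degrees in $S=\CC[x_0,x_1,x_2,x_3]$. Then the
Hilbert series of $S/(f_1,\dots,f_r)$ is
$$\left[\frac{\prod_{i=1}^r(1-z^{d_i})}{(1-z)^4}\right].$$
\end{mainthm}

For $n\ge4$ and $r\ge n+2$, the earlier results restrict either the
generators or the degree in which the Hilbert function is computed. For
forms of one degree $d$, Hochster and Laksov \cite{HL} proved the formula
in degree $d+1$. Further ranges of degrees, or of numbers of forms, were
obtained by Aubry \cite{Au}, Nenashev \cite{Ne}, Blomenhofer and Casarotti
\cite{BC}, and Boij, Dannetun and Lundqvist \cite{BDL}. Other cases are due
to Migliore and Mir\'o-Roig \cite{MM}, and Trung \cite{Tr} treated
sequences of degrees that grow fast enough. In four variables, the recent
work of Wang \cite{Wa} gives the conjecture for six forms of one degree
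$d\le30$, and part of the Hilbert function for large $d$. Specializing to a
hyperplane and then passing to a first order deformation is the principle
of the Horace method of Hirschowitz \cite{Hi} and of its differential
version \cite{AH}. Here it is applied to generators of an ideal instead of
multiple points.

As an application we deduce the weak Lefschetz property for algebras
defined by general forms in five variables. The conjecture itself remains
open for $n\ge5$. Our induction relies on the fact that, in four variables,
Koszul relations appear only in degrees in which the forms restrict onto
all functions on $\Gamma$. This is no longer true with more variables.

Section \ref{sec-points} contains what we need about finite sets in uniform
position. In Section \ref{sec-plane} we study plane curves through general
points, by a simpler version of the main argument. Section \ref{sec-num} is
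devoted to two numerical inequalities. The induction is carried out in
Section \ref{sec-four}, where large and small values of $t$ are treated
separately, and the Lefschetz properties are derived in Section
\ref{sec-lef}.

The ground field is $\CC$ throughout. Since the results concern generic
ranks of matrices defined over $\mathbb Q$, they hold over every field of
characteristic zero.

\section{Finite sets in uniform position}\label{sec-points}

Graded pieces and Hilbert functions are zero in negative degrees. We write
$p(v)$ for the dimension of the space of ternary forms of degree $v$, so
that $p(v)=\binom{v+2}{2}$ for $v\ge0$. All our parameter spaces are
irreducible. Thus, to bound from below the general rank of a linear map it
is enough to exhibit one value of the parameters.

\begin{lemma}\label{deform}
Let $\Phi_0,\Phi_1\colon U\to W$ be linear maps of finite dimensional
spaces such that $\Ima\Phi_0+\Phi_1(\Ker\Phi_0)=W$. Then
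$\Phi_0+\varepsilon\Phi_1$ is surjective for general $\varepsilon$.
\end{lemma}

\begin{proof}
Let $U'$ be a complement of $\Ker\Phi_0$. Consider the map which is
$\Phi_0+\varepsilon\Phi_1$ on $U'$ and $\Phi_1$ on $\Ker\Phi_0$. It is
surjective for $\varepsilon=0$, hence for general $\varepsilon$, and for
$\varepsilon\ne0$ it has the same image as $\Phi_0+\varepsilon\Phi_1$.
\end{proof}

We recall two classical theorems. The first is due to Harris \cite{Ha}
(see \cite[Chapter III, \S1]{ACGH}) and the second to Rado \cite{Ra}.

\begin{thm}\label{harris}
Let $C\subset\PP^k$ be an integral curve. The variety of pairs formed by a
hyperplane transversal to $C$ and an ordering of its points of intersection
with $C$ is irreducible.
\end{thm}

\begin{thm}\label{rado}
Let $L_1,\dots,L_c$ be subspaces of a vector space such that, for every
$k$, the sum of any $k$ of them has dimension at least $k$. Then there are
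linearly independent vectors $v_1\in L_1,\dots,v_c\in L_c$.
\end{thm}

Let $C\subset\PP^k$ be a smooth connected curve, let $(M_j)_{j\in O}$ be a
finite family of line bundles on $C$, and let
$V\subset\bigoplus_{j\in O}H^0(C,M_j)$ be a subspace. Let $\Gamma$ be a
hyperplane section of $C$ which is general with respect to these data. We
trivialize the $M_j$ at the points of $\Gamma$ and denote by
$$K\subset\bigoplus_{j\in O}\CC^\Gamma$$
the restriction of $V$. For $I\subset O$ we denote by $K_I$ the image, and
by $K^I$ the kernel, of the projection $K\to\bigoplus_{i\in I}\CC^\Gamma$.

\begin{prop}\label{uniform}
\begin{enumerate}
\item For $l\in O$, the restriction of $K_{\{l\}}$ to any subset
$Z\subset\Gamma$ with $|Z|=\dim K_{\{l\}}$ is an isomorphism onto $\CC^Z$.
\item Let $I\subset O$ and let $Z\subset\Gamma$ satisfy $|Z|\le\dim K^I$.
There are functions $\lambda_j\in\CC^Z$, $j\in O\setminus I$, such that
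$w\mapsto\sum_{j\notin I}\lambda_jw_j|_Z$ maps $K^I$ onto $\CC^Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be either $K_{\{l\}}$ or $K^I$, and for $Z\subset\Gamma$ let
$\nu(Z)$ be the dimension of the restriction of $E$ to $Z$. This number is
the rank, or the difference of two ranks, of evaluation maps defined on the
fixed space $V$. If we specify $Z$ by the positions of its points in an
ordering of $\Gamma$, these ranks are constant on a dense open subset of
the variety of Theorem \ref{harris}. All the orderings of a general
hyperplane section lie in that subset. Hence $\nu(Z)$ depends only on
$|Z|$, and we write it as $\nu(|Z|)$.

For $q\in\Gamma$ let $L_q\subset E^*$ be spanned by the functionals
$w\mapsto w_j(q)$. Then $\nu(Z)=\dim\sum_{q\in Z}L_q$. It follows that the
differences $\nu(k+1)-\nu(k)$ form a non-increasing sequence of
non-negative integers, whose sum is $\dim E$. Therefore
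$\nu(k)\ge\min(k,\dim E)$. This proves the first statement, and the second
follows from Theorem \ref{rado}.
\end{proof}

Now let $\Gamma\subset\PP^k$, $k\ge2$, be the intersection of $k$ general
hypersurfaces of degrees $b_1,\dots,b_k$. Let $R$ be its homogeneous
coordinate ring, and put
$$\rho(v)=\dim R_v,\qquad N=b_1\cdots b_k,\qquad
\sigma=b_1+\dots+b_k-k-1.$$
The differences $\rho(v)-\rho(v-1)$ are the coefficients of
$\prod_i(1+z+\dots+z^{b_i-1})$. Thus $\rho$ increases strictly from
$\rho(-1)=0$ to $\rho(\sigma+1)=N$, it is constant afterwards, and
\begin{equation}\label{sym}
\rho(v)+\rho(\sigma-v)=N\qquad\text{for all }v.
\end{equation}
It follows that
\begin{equation}\label{over}
\rho(e)+\rho(t-e)>\rho(t)\qquad\text{if }t\ge\sigma\text{ and }0\le e\le t.
\end{equation}
Indeed, for $t=\sigma$ the two sides are $N$ and $N-1$. For $t>\sigma$ we
have $\rho(t)=N$ and $\rho(t-e)>\rho(\sigma-e)=N-\rho(e)$.

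Let us apply Proposition \ref{uniform} to the curve cut out by the first
$k-1$ hypersurfaces, embedded by the forms of degree $b_k$. We find that
evaluation at any $\rho(v)$ points of $\Gamma$ is an isomorphism on $R_v$.
In particular, every subset with fewer than $\rho(v)$ points is exactly the
zero set in $\Gamma$ of an element of $R_v$.

\begin{prop}\label{triangular}
Let $t\ge\sigma$, let $1\le e_1,\dots,e_s\le t$ with $s\ge1$, and let
$Z\subset\Gamma$ be such that $|Z|<\rho(e_i)$ for all $i$. Suppose that
$\sum_i\rho(t-e_i)\ge\rho(t)-|Z|$. Then there are $g_i\in R_{e_i}$
vanishing on $Z$ such that $\sum_ig_iR_{t-e_i}$ is the space of all
elements of $R_t$ vanishing on $Z$. If $Z$ is empty, $g_1$ can be taken to
be a power of a linear form.
\end{prop}

\begin{proof}
Let $j$ be the largest index with $\sum_{i\ge j}\rho(t-e_i)\ge\rho(t)-|Z|$.
Choose disjoint subsets $\Gamma_j,\dots,\Gamma_s$ of $\Gamma\setminus Z$,
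with $\rho(t)-|Z|$ points in all, such that $|\Gamma_i|=\rho(t-e_i)$ for
$i>j$ and $|\Gamma_j|\le\rho(t-e_j)$. For $i\ge j$ the set
$Z\cup\Gamma_j\cup\dots\cup\Gamma_{i-1}$ has fewer than $\rho(e_i)$ points.
For $i=j$ this is the hypothesis on $Z$. For $i>j$ the set has at most
$\rho(t)-\rho(t-e_i)$ points, and we use (\ref{over}). Let $g_i$ have
exactly this zero set.

Then $g_iR_{t-e_i}$ vanishes on $\Gamma_j,\dots,\Gamma_{i-1}$ and restricts
onto $\CC^{\Gamma_i}$. The sum of these spaces therefore has dimension at
least $\rho(t)-|Z|$, as required. For $i<j$ we take any $g_i$ vanishing on
$Z$. If $Z$ is empty, a power of a linear form without zeros on $\Gamma$ is
an allowed choice for $g_1$, whether $j=1$ or $j>1$.
\end{proof}

\section{Plane curves through general points}\label{sec-plane}

Let $Q$ be the polynomial ring in three variables. For a finite set
$Z\subset\PP^2$ we denote by $I_Z(v)\subset Q_v$ the space of forms
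vanishing on $Z$. When $c=0$ the next result is part of Anick's theorem
\cite{An}, which is not used in the proof.

\begin{prop}\label{plane}
Let $\delta\ge1$, $0\le c\le p(\delta-2)$ and $t\ge\delta-1$. Let
$d_1,\dots,d_r\ge\delta$ be such that $d_i+d_j>t$ for $i\ne j$. If $Z$ is a
set of $c$ general points and the $f_i\in I_Z(d_i)$ are general, then
$$\bigoplus_{i=1}^rQ_{t-d_i}\longrightarrow I_Z(t),\qquad
(w_i)\longmapsto\sum_if_iw_i,$$
is injective or surjective.
\end{prop}

\begin{proof}
We use induction on $t$. Forms of degree greater than $t$ can be discarded,
and if none is left there is nothing to prove. After adding forms of degree
$t$ if necessary, it is enough to prove surjectivity when
\begin{equation}\label{count}
\sum_ip(m_i)\ge p(t)-c,\qquad\text{where }m_i=t-d_i.
\end{equation}
We may assume that $\delta=d_1\le\dots\le d_r\le t$. Since
$p(t)-p(m_1)\ge p(d_1)-1>c$, we have $r\ge2$. It suffices to find one
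example in which $Z$ imposes independent conditions on forms of degree
$d_1$, because such choices of $(Z,f_1,\dots,f_r)$ form a vector bundle
over an irreducible variety.

Suppose first that $t\ge d_1+d_2-3$. Take $f_1,f_2$ general, let $\Gamma$
be their zero set, and let $Z$ consist of $c$ points of $\Gamma$. We have
$\rho(t)=p(t)-p(m_1)-p(m_2)$ and $c<\rho(d_1-1)$, and $\rho(m_i)=p(m_i)$
for $i\ge3$. By (\ref{count}), Proposition \ref{triangular} provides
$f_3,\dots,f_r$.

Suppose now that $t\le d_1+d_2-4$, so that $d_1\ge4$ and $m_j<d_1$ for
$j\ge2$. Put $c'=\min(c,d_1-1)$ and $c''=c-c'$, so that $c''\le p(d_1-3)$.
Let $Z''$ be a set of $c''$ general points, and take general forms
$f_1\in I_{Z''}(d_1)$ and $g_j\in I_{Z''}(d_j-1)$, $j\ge2$. The curve
$C=\{f_1=0\}$ is smooth and $Z''$ imposes independent conditions in degree
$d_1-3$, as one sees by taking general points on a smooth curve. Let
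$A=Q/(f_1)$, and let $V$ and $V'$ be the kernels of the maps
$$\bigoplus_{j\ge2}A_{m_j}\to A_{t-1},\qquad
\bigoplus_{j\ge2}A_{m_j-1}\to A_{t-2}$$
defined by the $g_j$. Set
\begin{align*}
s&=\sum_{j\ge2}p(m_j)+p(m_1-1)-p(t-1)+c'',\\
s'&=\sum_{j\ge2}p(m_j-1)+p(m_1-2)-p(t-2)+c''.
\end{align*}
By (\ref{count}) we have $s\ge d_1-c'$. The induction hypothesis, with
$\delta=d_1-1$, applies to $f_1,g_2,\dots,g_r$ in degrees $t-1$ and $t-2$.
It shows that these forms generate $I_{Z''}(t-1)$, that $\dim V=s$, and
that $\dim V'=\max(s',0)$. Moreover (\ref{count}) gives
$$(m_1+2)\sum_{j\ge2}(m_j+1)\ge2\bigl(p(t)-p(m_1)-c\bigr)
\ge d_1(d_1+2m_1+3)-d_1(d_1-1).$$
The last term is $2d_1(m_1+2)$, and hence
$s-s'=\sum_{j\ge2}(m_j+1)-d_1\ge d_1$.

Let $x$ be a general linear form and $\Gamma=C\cap\{x=0\}$. The restriction
of $V$ to $\Gamma$ is $K=V/xV'$, and we have just seen that
$\dim K\ge d_1-c'$. Choose $Z'\subset\Gamma$ with $c'$ points and put
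$Z=Z'\cup Z''$. Since $\Gamma$ consists of $d_1$ points of a line that
misses $Z''$, the set $\Gamma\cup Z''$ imposes independent conditions in
all degrees $\ge d_1$. By Proposition \ref{uniform}, with $I$ empty, there
are therefore $u_j\in I_Z(d_j)$ such that $w\mapsto\sum u_jw_j$ maps $V$
onto $\CC^{\Gamma\setminus Z'}$. On the other hand, the forms $xg_j$
generate all the elements of $A_t$ that vanish on $\Gamma\cup Z''$, and $V$
is their space of syzygies in degree $t$. By Lemma \ref{deform}, the forms
$f_1$ and $f_j=xg_j+\varepsilon u_j$ generate $I_Z(t)$ for general
$\varepsilon$.
\end{proof}

\section{Numerical estimates}\label{sec-num}

We denote by $F_t(d_1,\dots,d_r)$ the coefficient of $z^t$ in
$\prod_i(1-z^{d_i})/(1-z)^4$. Given $d_1\le d_2$, from now on $\rho$ is the
Hilbert function of a complete intersection of type $(d_1,d_2)$ in $\PP^2$,
and
$$N=d_1d_2,\qquad\sigma=d_1+d_2-3,\qquad h(v)=\sum_{w\le v}\rho(w).$$
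Thus $h$ is the Hilbert function of a complete intersection of the same
type in $\PP^3$. If $t$ is smaller than the sum of any three of
$d_3,\dots,d_r$, then
\begin{equation}\label{pairs}
F_t(d_1,\dots,d_r)=h(t)-\sum_{j\ge3}h(t-d_j)+\sum_{3\le j<k}h(t-d_j-d_k).
\end{equation}
We recall that a convolution of log-concave sequences without internal
zeros is log-concave. Hence $\rho$ is log-concave, and the coefficients of
a product of polynomials $1+z+\dots+z^{b-1}$ are symmetric and unimodal.

The first estimate will ensure that there are enough syzygies.

\begin{prop}\label{enough}
Let $d_1\le\dots\le d_r\le t$ with $r\ge3$. If the right hand side of
\emph{(\ref{pairs})} is not positive, then $r\ge4$ and
$$\sum_{j\ge3}\rho(t-d_j)\ge2\rho(t).$$
\end{prop}

\begin{proof}
Put $d=d_3$, $m=t-d$ and $\eta(v)=h(v)-h(v-d)$. The hypothesis implies that
$0<\eta(t)\le\sum_{j\ge4}\eta(t-d_j)$, so $r\ge4$. By log-concavity,
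$\eta(v)/\rho(v)=\sum_{k=0}^{d-1}\rho(v-k)/\rho(v)$ is non-decreasing for
$v\ge0$. Therefore
$$\sum_{j\ge3}\rho(t-d_j)\ge\frac{\rho(m)}{\eta(m)}
\bigl(\eta(m)+\eta(t)\bigr),$$
and it is enough to prove that
\begin{equation}\label{star}
2\rho(t)\,\frac{\eta(m)}{\rho(m)}\le\eta(m)+\eta(t)=h(t)-h(m-d).
\end{equation}
If $m\ge\sigma+1$ this is clear, since $\rho(m)=\rho(t)$ and
$\eta(m)\le\eta(t)$.

Let $m\le\sigma$. The weights $\omega(v)=\rho(v)-\rho(v-1)$ are symmetric
and unimodal on $[0,\sigma+1]$. Thus the weighted mean of $v$ over
$0\le v\le m$ is at least $m/2$, because $\omega(v)\le\omega(m-v)$ for
$v\le m/2$. The weighted mean over $0\le v\le t$ is at most
$(\sigma+1)/2\le d-1$. Since $h(w)=\sum_{v\le w}(w+1-v)\omega(v)$, we get
$$2h(m)\le(m+2)\rho(m),\qquad h(t)\ge(m+2)\rho(t).$$
Hence $2\rho(t)h(m)/\rho(m)\le h(t)$. As $2\rho(t)/\rho(m)\ge1$, this gives
(\ref{star}).
\end{proof}

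The second estimate bounds the Koszul relations that are created when the
degrees of the forms are lowered.

\begin{prop}\label{few}
Let $d_1\le d_2$, and let $e_0\le\dots\le e_s$ be positive integers with
$e_0\ge d_2-1$. Let $\tau$ be smaller than the sum of any three of the
$e_i$. Suppose that $F_\tau(d_1,d_2,e_0,\dots,e_k)>0$ for all $k\le s$, and
that $e_i+e_j\le\tau$ for at least two pairs $i<j$. Then
$$\sum_{i<j}\rho(\tau-e_i-e_j)\le\frac{d_1(d_1-1)}{2}.$$
\end{prop}

\begin{proof}
For $y\ge0$ put $P(y)=1+\dots+y$ and $T(y)=P(1)+\dots+P(y)$. Then
$\rho(y-1)\le P(y)$ and $h(y-1)\le T(y)$, with equality if $y\le d_1$. If
$y_1\ge\dots\ge y_k\ge1$, we have
\begin{equation}\label{super}
P(y_1+\dots+y_k)\ge\sum_jjP(y_j),\qquad
T(y_1+\dots+y_k)\ge\sum_jjT(y_j),
\end{equation}
because $y_1+\dots+y_{j-1}+v\ge jv$ for $1\le v\le y_j$, and
$P(jv)\ge jP(v)$.

Now let $y_j=\tau+1-e_0-e_j$ for $j\ge1$. An index with $y_j\le0$
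contributes nothing to the sum and can be discarded. So we may assume that
$y_1\ge\dots\ge y_s\ge1$, and $s\ge2$ by hypothesis. For $i<j$ we have
$\tau-e_i-e_j\le y_j-1$, so the sum to be estimated is at most
$\sum_jjP(y_j)$. By (\ref{super}) it suffices to prove that
$y_1+\dots+y_s\le d_1-1$.

The function $\beta(v)=F_v(d_1,d_2,e_0,e_1)$ is symmetric and unimodal on
the interval $[0,\sigma-1+e_0+e_1]$. By hypothesis
$\beta(\tau)>\beta(\tau-e_2)$, and hence $2\tau-e_2<\sigma-1+e_0+e_1$. This
gives
$$y_1+y_2\le\sigma-e_0\le d_1-2.$$
Suppose that $Y=y_1+\dots+y_k\ge d_1$ for some $k$, and take $k$ minimal.
Then $k\ge3$. We show that $F=F_\tau(d_1,d_2,e_0,\dots,e_k)$ is not
positive, which is a contradiction.

We split the sum $h(\tau-e_j)=\sum_{v\le e_0+y_j-1}\rho(v)$ into three
parts. The terms with $v\le d_1-y_j-2$ give $T(d_1-1-y_j)$. By (\ref{sym}),
the $d_2-d_1+2y_j$ terms with $d_1-y_j-1\le v\le d_2+y_j-2$ have mean
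$N/2$. Each of the remaining $e_0-d_2+1$ terms is at least $N/2$. Hence
$$h(\tau-e_j)\ge T(d_1-1-y_j)+Ny_j+\tfrac N2(e_0+1-d_1).$$
Also $h(\tau)-h(\tau-e_0)\le Ne_0$. Put $b=Y-d_1+1\ge1$. Since $k\ge2$ and
$e_0+1\ge d_1$, formula (\ref{pairs}) yields
$$F\le-Nb-\sum_{j=1}^kT(Y-y_j-b)+\sum_{j=1}^kjT(y_j).$$
By the minimality of $k$ we have $Y-y_j\le d_1-1$ for all $j\le k$, so that
$$T(Y-y_j)-T(Y-y_j-b)\le bP(d_1-1)\le Nb/2.$$
Using this for $j=k-1$ and $j=k$, we obtain
$$F\le\sum_{j=1}^kjT(y_j)-T(Y-y_k)-T(Y-y_{k-1}).$$
Finally, (\ref{super}) gives $T(Y-y_k)\ge\sum_{j<k}jT(y_j)$ and
$T(Y-y_{k-1})\ge\binom k2T(y_k)\ge kT(y_k)$. Therefore $F\le0$.
\end{proof}

\section{General forms in four variables}\label{sec-four}

Let $S=\CC[x_0,x_1,x_2,x_3]$. In the statement that we prove by induction,
the forms indexed by a set $J$ have a common linear factor. The next
definition specifies the sets that are allowed.

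\begin{defin}\label{adm}
Let $d_1\le\dots\le d_r$ be positive integers and let $t\ge0$. A subset
$J\subset\{3,\dots,r\}$ is admissible in degree $t$ if either $|J|\le1$, or
$$t\le\sigma\qquad\text{and}\qquad\sum_{j\in J}\rho(t-d_j)\le\rho(t-1),$$
where $\rho$ and $\sigma$ are those associated with $d_1,d_2$.
\end{defin}

\begin{thm}\label{bound}
Let $J$ be admissible in degree $t$. Let $x$ be a general linear form, let
$f_i\in S_{d_i}$ be general for $i\notin J$, and let $f_j\in xS_{d_j-1}$ be
general for $j\in J$. Then
$$\dim\bigl(S/(f_1,\dots,f_r)\bigr)_t\le
\max\bigl(F_t(d_1,\dots,d_r),0\bigr).$$
\end{thm}

The proof takes up the next four subsections. We fix $t$ and assume the
theorem in all smaller degrees, for all sequences $(d_i)$ and all
admissible sets. It is enough to exhibit one choice of $x$ and of the
$f_i$, with $x$ dividing $f_j$ for $j\in J$, for which the bound holds.

\subsection{Preliminary reductions}

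Forms of degree greater than $t$ affect neither side of the inequality, so
we assume $d_r\le t$. If $r\le2$ the forms are a regular sequence and
equality holds. This covers the case $t=0$. Let $r\ge3$ and write
$F=F_t(d_1,\dots,d_r)$. If $F>0$ we add $F$ general forms of degree $t$,
with indices outside $J$. This lowers $F$ to zero and lowers the left hand
side by at most $F$. Hence we may assume that
$$F\le0,$$
and we have to find forms that generate $S_t$. We put $O=\{3,\dots,r\}$ and
$m_i=t-d_i$.

We claim that $J\ne O$. If $|J|\le1$, this holds because $F\le0$ forces
$r\ge4$. If $|J|\ge2$, then $t\le\sigma$ and (\ref{pairs}) is valid, so the
claim follows from Proposition \ref{enough} and Definition \ref{adm}. Let
$l$ be the smallest element of $O\setminus J$.

Suppose that $|J|\le1$ and $t\ge d_1+d_2+d_l-4$. Take $f_1,f_2,f_l$
general, and let $\rho'$ be the Hilbert function of the finite set that
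they define in $\PP^3$. We have
$$\sum_{j\in O\setminus\{l\}}\rho'(m_j)\ge\rho'(t).$$
Indeed, if $d_j+d_k\le t$ for two distinct $j,k\in O\setminus\{l\}$, then
$\rho'(m_j)+\rho'(m_k)\ge\rho'(d_k)+\rho'(m_k)>\rho'(t)$ by (\ref{over}).
Otherwise the inequality says exactly that $F\le0$. Proposition
\ref{triangular}, with $Z$ empty, now provides the remaining forms, and any
prescribed one of them can be taken to be a power of a linear form. So the
theorem holds in this case.

In the remaining cases we have
\begin{equation}\label{range}
d_2\ge2,\qquad t\le\sigma+d_l-2,\qquad
t<d_i+d_j+d_k-3\quad\text{for distinct }i,j,k\in O.
\end{equation}
If $|J|\ge2$, this follows from $1\le t\le\sigma$. If $|J|\le1$, the second
inequality is our assumption. It implies the first one because $d_l\le t$,
and the third one because $l\le4$.

\subsection{The space of syzygies}

We choose general forms $f_1,f_2$ and $g_j\in S_{d_j-1}$, $j\in O$, and
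then a general linear form $x$. Let
$$A=S/(f_1,f_2),\qquad R=A/xA.$$
These are the homogeneous coordinate rings of a smooth connected curve $C$
and of its plane section $\Gamma$, which is a general complete intersection
in the plane $x=0$. Their Hilbert functions are $h$ and $\rho$. Define
$$V=\Bigl\{(w_j)\in\bigoplus_{j\in O}A_{m_j}:\ \sum_jg_jw_j=0\Bigr\},$$
and let $K\subset\bigoplus_{j\in O}R_{m_j}$ be the restriction of $V$ to
$\Gamma$. Since $V$ does not depend on $x$, we are in the situation of
Proposition \ref{uniform}, whose notation we keep.

For $I\subset O$ let $\mathfrak a_I\subset A$ be the ideal generated by the
forms $xg_i$ with $i\in I$ and $g_j$ with $j\in O\setminus I$. We put
$$H_I=\dim(A/\mathfrak a_I)_{t-1},\qquad
\Lambda_I=\sum_{\substack{j<k\\ j,k\in O\setminus I}}\rho(t+1-d_j-d_k).$$
Together with $f_1,f_2$, these generators have degrees $d_1$, $d_2$, $d_i$
($i\in I$) and $d_j-1$ ($j\in O\setminus I$). As $d_i\ge d_2$, we can
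arrange these degrees in non-decreasing order so that no element of $I$
takes one of the first two places. We say that $I$ is \emph{good} if it is
then admissible in degree $t-1$. In particular $I$ is good if $|I|\le1$.

\begin{lemma}\label{residual}
\begin{enumerate}
\item If $I$ is good, then
$H_I\le\max\bigl(\sum_{i\in I}\rho(m_i)+\Lambda_I-\rho(t),\,0\bigr)$.
\item If $H_I\ne0$ and the sum $\Lambda_I$ has at least two nonzero terms,
then $\Lambda_I\le d_1(d_1-1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{range}), formula (\ref{pairs}) computes both $F$ and the
coefficient $F_{t-1}$ for the new degrees. We compare the two expressions.
The term $h(t)$ decreases by $\rho(t)$. The term $h(m_i)$ decreases by
$\rho(m_i)$ if $i\in I$, and is unchanged otherwise. The term of a pair
$j,k$ increases by $\rho(t+1-d_j-d_k)$ if $j,k\notin I$, and does not
increase otherwise. Since $F\le0$, the first statement follows from the
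induction hypothesis.

If $H_I\ne0$, then $f_1,f_2$ and any subset of the general forms $g_j$,
$j\notin I$, fail to generate $S_{t-1}$. By the induction hypothesis, all
the corresponding coefficients $F_{t-1}$ are positive. We conclude by
Proposition \ref{few}, applied to $\tau=t-1$ and to the numbers $d_j-1$
with $j\in O\setminus I$.
\end{proof}

\begin{prop}\label{syz}
\begin{enumerate}
\item The forms $g_j$ generate $A_{t-1}$.
\item $\dim K\ge\rho(t)$.
\item For every $I\subset O$, the codimension of $K_I$ in
$\bigoplus_{i\in I}R_{m_i}$ is $H_I$.
\item The projection $K\to K_{O\setminus J}$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
1. Suppose that $H_\emptyset\ne0$. Lemma \ref{residual} gives
$\Lambda_\emptyset>\rho(t)$. In particular $\Lambda_\emptyset$ has a
nonzero term, so that $t+1\ge2d_2\ge\sigma+3$ and $\rho(t)=N$. But
$\Lambda_\emptyset\le N$: this is clear if there is only one nonzero term,
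and otherwise it follows from the second part of Lemma \ref{residual}. This
is a contradiction.

2. By the first statement, $\dim V=\sum_{j\in O}h(m_j)-h(t-1)$. Since $x$
is not a zero divisor in $A$, we have $K=V/xV'$, where $V'$ is the kernel
of the map $\bigoplus_jA_{m_j-1}\to A_{t-2}$ defined by the $g_j$. If $H'$
is the dimension of the cokernel of that map, we obtain
$$\dim K=\rho(t)+E-H',\qquad\text{where}\quad
E=\sum_{j\in O}\rho(m_j)-\rho(t)-\rho(t-1).$$
By (\ref{pairs}) we have $F_{t-2}(d_1,d_2,d_3-1,\dots,d_r-1)=F+E$, and by
Proposition \ref{enough} we have $E\ge0$. The induction hypothesis gives
$H'\le\max(F+E,0)\le E$.

3. The map $\bigoplus_{i\in I}R_{m_i}\to(A/\mathfrak a_I)_{t-1}$ that sends
$(w_i)$ to $\sum g_iw_i$ is well defined, and its kernel is $K_I$. It is
surjective by the first statement.

4. An element $w$ of the kernel satisfies $\sum_{j\in J}g_jw_j=0$ in
$R_{t-1}$. If $|J|\le1$ this forces $w=0$, because the $g_j$ have no zeros
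on $\Gamma$. If $|J|\ge2$, then $t\le\sigma$ and the inequality of
Definition \ref{adm} reads
$$p(m_1-1)+p(m_2-1)+\sum_{j\in J}p(m_j)\le p(t-1).$$
The restrictions of $f_1$, $f_2$ and the $g_j$, $j\in J$, to the plane
$x=0$ are general, and the sum of any two of their degrees exceeds $t-1$.
By Proposition \ref{plane}, with $c=0$ and $\delta=1$, they have no syzygy
in degree $t-1$. Hence $w=0$.
\end{proof}

We can now state the criterion that will complete the induction. For
$Z\subset\Gamma$ we denote by $R_t(-Z)$ the space of elements of $R_t$ that
vanish on $Z$.

\begin{prop}\label{criterion}
Suppose that there are $I\subset O\setminus J$, a subset $Z\subset\Gamma$
with $|Z|\le\rho(d_l)$, and forms $u_i\in S_{d_i}$, $i\in I$, such that
$w\mapsto\sum_{i\in I}u_iw_i$ is an isomorphism of $K_I$ onto $R_t(-Z)$.
Then there are $f_j\in S_{d_j}$, $j\in O$, that generate $A_t$ and such
that $x$ divides $f_j$ for $j\in J$.
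\end{prop}

\begin{proof}
Since $|Z|\le\rho(d_l)\le\rho(t)$, we have $R_t/R_t(-Z)=\CC^Z$. Thus the
map $K\to R_t$ defined by the $u_i$ has kernel $K^I$ and cokernel $\CC^Z$.
By Proposition \ref{syz} we have $\dim K^I\ge|Z|$, and we can identify $K$
with $K_{O\setminus J}$. We apply Proposition \ref{uniform} to the
projection of $V$ to the components indexed by $O\setminus J$. We get
functions $\lambda_j\in\CC^Z$, $j\in O\setminus(I\cup J)$, such that
$w\mapsto\sum\lambda_jw_j|_Z$ maps $K^I$ onto $\CC^Z$. For these indices
$d_j\ge d_l$, so $\lambda_j$ is the restriction of a form $u_j$ of degree
$d_j$. We multiply these forms by a common general scalar and put $u_j=0$
for $j\in J$. By Lemma \ref{deform}, the map
$$K\longrightarrow R_t,\qquad w\longmapsto\sum_{j\in O}u_jw_j,$$
is surjective.

Consider now the maps $\Phi_0,\Phi_1\colon\bigoplus_{j\in O}A_{m_j}\to A_t$
defined by the $xg_j$ and by the $u_j$, respectively. The kernel of
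$\Phi_0$ is $V$, and by Proposition \ref{syz} its image is $xA_{t-1}$. We
have just seen that $\Phi_1(V)$ maps onto $A_t/xA_{t-1}$. By Lemma
\ref{deform} again, the forms $f_j=xg_j+\varepsilon u_j$ have the required
properties for general $\varepsilon$.
\end{proof}

It remains to verify the hypothesis of Proposition \ref{criterion}.

\subsection{Large $t$}

Here we suppose that $t\ge\sigma$. If $\rho(d_l)=\rho(t)$, we take $I$
empty and let $Z$ be any set of $\rho(t)$ points of $\Gamma$. Then both
$K_I$ and $R_t(-Z)$ are zero. Otherwise we take $I=\{l\}$ and use the
following bound.

\begin{lemma}\label{large}
If $t\ge\sigma$ and $\rho(d_l)<\rho(t)$, then
$\dim K_{\{l\}}>\rho(t)-\rho(d_l)$.
\end{lemma}

\begin{proof}
By Proposition \ref{syz} we have $\dim K_{\{l\}}=\rho(m_l)-H_{\{l\}}$. If
$H_{\{l\}}=0$, the statement is (\ref{over}). If $H_{\{l\}}\ne0$, Lemma
\ref{residual} gives $\dim K_{\{l\}}\ge\rho(t)-\Lambda_{\{l\}}$, and it is
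enough to show that $\Lambda_{\{l\}}<\rho(d_l)$.

By (\ref{range}) we have $t+1-d_j-d_k<d_l$ for $j,k\in O$. Since
$\rho(d_l)<N$, each term of $\Lambda_{\{l\}}$ is smaller than $\rho(d_l)$.
This settles the case of at most one nonzero term. If there are at least
two, Lemma \ref{residual} gives
$\Lambda_{\{l\}}\le d_1(d_1-1)/2<\rho(d_1-1)\le\rho(d_l)$.
\end{proof}

Note that $\dim K_{\{l\}}\le\rho(m_l)\le\rho(t)$. Let $Z$ be any set of
$\rho(t)-\dim K_{\{l\}}$ points of $\Gamma$. By Lemma \ref{large} we have
$|Z|<\rho(d_l)$, so there is a form $u_l$ of degree $d_l$ whose zero set in
$\Gamma$ is $Z$. The set $\Gamma\setminus Z$ has at least $\dim K_{\{l\}}$
points. Hence multiplication by $u_l$ is injective on $K_{\{l\}}$, by
Proposition \ref{uniform}. Its image is contained in $R_t(-Z)$ and has the
same dimension. Thus Proposition \ref{criterion} applies.

\subsection{Small $t$}

Here we suppose that $t<\sigma$. Then $m_j\le d_1-4$ for $j\ge2$, and
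therefore
$$\rho(m_j)=p(m_j)\quad(j\ge2),\qquad\rho(t)=p(t)-p(m_1)-p(m_2).$$
Moreover all the sums $\Lambda_I$ vanish.

We have $\sum_{j\in J}\rho(m_j)\le\rho(t-1)$, trivially if $|J|\le1$ and by
definition otherwise. So Proposition \ref{enough} gives
$\sum_{j\in O\setminus J}p(m_j)\ge\rho(t)$. Let $I$ be a maximal subset of
$O\setminus J$ such that
$$c=\rho(t)-\sum_{i\in I}p(m_i)\ge0.$$
If $I=O\setminus J$ then $c=0$, and otherwise $c<p(m_j)$ for some $j\in O$.
In both cases $c\le p(d_1-4)$.

\begin{lemma}\label{small}
The set $I$ is good, and $K_I=\bigoplus_{i\in I}R_{m_i}$.
\end{lemma}

\begin{proof}
The second statement follows from the first, by Lemma \ref{residual} and
Proposition \ref{syz}. Let $d_1'\le d_2'$ be the two smallest degrees in
the sequence attached to $I$, and let $\rho'$ and $\sigma'$ be associated
with them. We have $d_1'\ge d_1-1$ and $d_2'\ge d_2-1$. Hence
$t-1\le\sigma-2\le\sigma'$ and
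$$\rho'(t-2)\ge p(t-2)-p(m_1-1)-p(m_2-1).$$
Since $\rho'\le p$, it is enough to prove that
\begin{equation}\label{layers}
\sum_{i\in I\cup\{2\}}p(m_i-1)\le p(t-2)-p(m_1-1).
\end{equation}
Put $\mu=m_2$ and $b=d_1+2m_1$. The right hand side of (\ref{layers}) is
$(d_1-1)b/2$. Since $p(m-1)/p(m)=m/(m+2)$ and $c\ge0$, the left hand side
is at most
$$\frac{\mu}{\mu+2}\bigl(p(t)-p(m_1)\bigr)
=\frac{\mu}{\mu+2}\cdot\frac{d_1(b+3)}{2}.$$
So (\ref{layers}) follows from $3\mu d_1+\mu b\le2(d_1-1)b$, which holds
because $3\mu\le b$ and $\mu\le d_1-4$.
\end{proof}

We apply Proposition \ref{plane} in the plane $x=0$, with $\delta=d_1$, to
$c$ points and to the degrees $d_i$ with $i\in\{1,2\}\cup I$. As
$\sum_{i\in\{1,2\}\cup I}p(m_i)=p(t)-c$, the map considered there is
bijective for a general choice of the points and of the forms.

Consider the triples formed by $c$ points that impose independent
conditions in degree $d_1$ and two forms of degrees $d_1,d_2$ vanishing on
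them. They form an irreducible variety. This variety dominates the space of
pairs of forms, since any $c$ points of a general complete intersection of
type $(d_1,d_2)$ give such a triple. The restrictions of $f_1,f_2$ to the
plane are a general pair. Therefore there are a subset $Z\subset\Gamma$
with $c$ points and forms $u_i$ of degrees $d_i$, $i\in I$, such that
$$\sum_{i\in I}u_iR_{m_i}=R_t(-Z).$$
By Lemma \ref{small}, and because $\dim K_I=\rho(t)-c$, the $u_i$ map $K_I$
isomorphically onto $R_t(-Z)$. Finally $c\le p(d_1-4)\le\rho(d_l)$, so
Proposition \ref{criterion} applies. This completes the proof of Theorem
\ref{bound}.

\subsection{The Hilbert series}

We recall the inequality of Fr\"oberg \cite{Fr}: for any forms of degrees
$d_1,\dots,d_r$ in $n$ variables, the Hilbert series of the quotient either
equals (\ref{fro}) or has the larger coefficient in the first degree in
which the two series differ.

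\begin{thm}\label{main}
If $f_1,\dots,f_r\in S$ are general forms of positive degrees
$d_1,\dots,d_r$, then the Hilbert series of $S/(f_1,\dots,f_r)$ is
$\bigl[\prod_i(1-z^{d_i})/(1-z)^4\bigr]$.
\end{thm}

\begin{proof}
For $r\le3$ the forms are a regular sequence. For $r\ge4$ let $t_0$ be the
first degree with $F_{t_0}(d_1,\dots,d_r)\le0$. By Theorem \ref{bound},
with $J$ empty, the quotient has dimension at most $F_t(d_1,\dots,d_r)$ in
each degree $t<t_0$. It vanishes in degree $t_0$, and hence in all higher
degrees. So its Hilbert series is coefficientwise at most the predicted
one, and Fr\"oberg's inequality forces equality.
\end{proof}

\section{Lefschetz properties of algebras defined by general forms}
\label{sec-lef}

A graded algebra $B$ has the weak Lefschetz property if multiplication by a
general linear form $B_{t-1}\to B_t$ is injective or surjective for every
$t$. It has the maximal rank property if the same is true for a general
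form of any positive degree. It is known that Fr\"oberg's conjecture
implies these properties for algebras defined by general forms, the first
one in one more variable (see \cite{MM,MN}). We include the short argument.

\begin{thm}
\begin{enumerate}
\item A quotient of $\CC[x_0,\dots,x_3]$ by general forms has the maximal
rank property.
\item A quotient of $\CC[x_0,\dots,x_4]$ by general forms has the weak
Lefschetz property.
\end{enumerate}
\end{thm}

\begin{proof}
Let $B$ be the quotient and let $d_1,\dots,d_r$ be the degrees of the
forms.

In the first case, let $f$ be a general form of degree $e$. If
$(B/fB)_t\ne0$, then Theorem \ref{main}, applied to $B$ and to $B/fB$,
gives $\dim(B/fB)_t=\dim B_t-\dim B_{t-e}$. Hence
$f\colon B_{t-e}\to B_t$ is injective.

In the second case, let $x$ be a general linear form, so that $B/xB$ is
defined by general forms in four variables. Suppose that $(B/xB)_t\ne0$. By
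Theorem \ref{main}, for every $v\le t$ we have
$$\dim B_v\le\sum_{w\le v}\dim(B/xB)_w=\sum_{w\le v}F_w(d_1,\dots,d_r).$$
The right hand side is the coefficient of $z^v$ in (\ref{fro}) for $n=5$.
By Fr\"oberg's inequality, equality holds for all $v\le t$. Thus
$\dim(B/xB)_t=\dim B_t-\dim B_{t-1}$, and $x\colon B_{t-1}\to B_t$ is
injective.
\end{proof}

\end{document}
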